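# Murphy's law for character varieties of homology spheres and knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed subvariety of an algebraic torus defined over $\overline{\mathbb Q}$ is a union of connected components of the $\mathrm{SL}_2(\mathbb C)$-character variety of a hyperbolic integral homology sphere. For $\mathrm{SU}(2)$, every compact real algebraic set occurs in this way up to homeomorphism. For character schemes we determine exactly which local rings occur at isolated irreducible characters. This settles a question of Kapovich and Millson. We prove analogous results for hyperbolic knots in $S^3$, and disprove the conjecture of Lê and Tran that character rings of knots are reduced.

## 1. Introduction

For a finitely generated group $\Gamma$, let $\mathcal R(\Gamma)$ and $\mathcal X(\Gamma)$ be its schemes of representations and characters in $\mathrm{SL}_2(\mathbb C)$. Let $X(\Gamma)=\mathcal X(\Gamma)_{\rm red}$ be the character variety. We use the same notation for manifolds and knots. All 3-manifolds are compact and connected, and homology spheres are integral.

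### Previous results

Kapovich and Millson [KM2] proved that every germ of an affine $\mathbb Q$-scheme of finite type at a rational point occurs in $\mathcal X(M)$ for some closed 3-manifold $M$, after multiplication by a smooth factor. Whether such universality holds for homology spheres has remained open; see [KM2, Question 8.2] and [BHK, §1].

For more restricted classes of manifolds, only particular singularities were known, to my knowledge.

* Some closed hyperbolic 3-manifolds have non-quadratic singularities [KM1].
* Boden, Herald and Kirk [BHK] found a graph homology sphere with a degenerate isolated $\mathrm{SU}(2)$-character, and another with a component that is not a manifold.
* Heusener and Porti [HP] found double and triple points for orbifolds, and non-reduced lines for graph manifolds with boundary.
* Detcherry [D] determined the character schemes of small Seifert manifolds. Their points have multiplicity at most two.

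Knots can have components of high dimension; see [CPY] and its references. Lê and Tran conjectured that $\mathcal X(K)$ is reduced for every knot $K\subset S^3$ [LT, Conjecture 2]. This is known for two-bridge knots, torus knots and $(-2,3,2n+1)$-pretzel knots; see [LT].

### New results

Call a variety *very affine* if it is a reduced closed subvariety of some $(\mathbb C^*)^n$, defined over $\overline{\mathbb Q}$. It may be reducible. Every variety over $\overline{\mathbb Q}$ is covered by very affine open sets.

**Theorem A.** *Every very affine variety is isomorphic to a union of connected components of $X(M)$, consisting of Zariski dense characters, for some hyperbolic homology sphere $M$.*

So every germ of a variety over $\overline{\mathbb Q}$ occurs, with no smooth factor.

**Theorem B.** *Every compact real algebraic set is homeomorphic to a union of connected components of $\mathrm{Hom}(\pi_1M,\mathrm{SU}(2))/\mathrm{SU}(2)$ for some hyperbolic homology sphere $M$.*

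By the Nash–Tognoli theorem, this includes every closed smooth manifold.

A *Milnor algebra* is a nonzero finite-dimensional algebra $\mathbb C[[x_1,\dots,x_n]]/(\partial f)$, where $f\in\overline{\mathbb Q}[x_1,\dots,x_n]$ and $(\partial f)$ is the ideal of partial derivatives.

**Theorem C.** *For a finite-dimensional local $\mathbb C$-algebra $\Lambda$, the following are equivalent.*

1. *$\Lambda$ is the local ring of $\mathcal X(M)$ at an irreducible character, for some closed orientable 3-manifold $M$.*
2. *The same holds with $M$ a hyperbolic homology sphere.*
3. *$\Lambda$ is a Milnor algebra.*

*Moreover, for closed orientable $M$ and $l\ge0$, the ring $\mathbb C[[x,y,z_1,\dots,z_l]]/(x,y)^2$ is never the completed local ring at an irreducible character.*

Thus, for homology spheres, the Kapovich–Millson theorem is true for varieties and false for schemes. The obstruction is the known description of $\mathcal X(M)$ as a critical locus (compare [AM]). The main content of Theorem C is that at isolated points there is no other obstruction.

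**Theorem D.**

1. *Every irreducible very affine variety of positive dimension is isomorphic to an irreducible component of $X(K)$ for some hyperbolic knot $K\subset S^3$.*
2. *For every very affine $V$ there are a hyperbolic knot $K$ and a finite set $C$ such that $V\times(\mathbb C^*\setminus C)$ is isomorphic to an open subset of $X(K)$.*
3. *For every Milnor algebra $\Lambda$, the ring $\Lambda[[s_1,s_2]]$ is a completed local ring of $\mathcal X(K)$ for some hyperbolic knot $K$.*
4. *The cable of slope $6/5$ on a trefoil has non-reduced character scheme.*

Each of (3) and (4) disproves the Lê–Tran conjecture. The proof of (4), in §7, is independent of §§2–6. Positive dimension is necessary in (1), by Thurston's dimension bound [CS].

### Method

The key idea of [HP] is that a relator can be imposed on characters by finitely many trace equations, indexed by short words in the generators. We use a version in which all test words lie in the normal closure of the relators (Lemma 4.3). These words can be carried by surgery curves without destroying the quotient group.

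Poincaré duality shows that, after a generic surgery, the traces of the surgery curves are locally constant. The trace equations therefore hold automatically near the characters of the quotient. In this way a 3-manifold group can be made to behave locally as if it satisfied arbitrary extra relations.

We use the following standard facts [LM, S]. An epimorphism of groups induces closed immersions of $\mathcal R$ and $\mathcal X$. Over the open set of irreducible characters, $\mathcal R\to\mathcal X$ is a principal $\mathrm{PGL}_2$-bundle, and $T_{\chi_\rho}\mathcal X(\Gamma)=H^1(\Gamma;\operatorname{Ad}\rho)$. We write $X^{\rm irr}$ for the irreducible locus, $t_\gamma$ for trace functions, and $\langle u,v\rangle=\operatorname{tr}(uv)$ on $\mathfrak g=\mathfrak{sl}_2$.

## 2. A group for each very affine variety

Let $V$ be very affine, defined over a number field $k$, and put $A=k[V]$. As a $\mathbb Q$-algebra, $A$ is generated by finitely many units.

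Choose a finite set $U\subset A^\times$, closed under inversion and containing $1,2,3,5$, such that $A$ has the following presentation over $\mathbb Q$. The generators are $\zeta_u$ for $u\in U$. The relations are $\zeta_1=1$, the integer linear relations among elements of $U$, and $\zeta_u\zeta_v=\zeta_{uv}$ whenever $u,v,uv\in U$. To obtain $U$, start from any finite generating set of units, and add all monomials up to a large degree and their inverses. In particular, $U$ may contain any prescribed finite set of units.

Put
$$e(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad h(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix}.$$
Let $\Gamma_V\subset \mathrm{SL}_2(A)$ be generated by $w$ and the $e(u)$, $u\in U$. We have
$$h(u)w=e(u)\,we(u^{-1})w^{-1}e(u),\qquad h(u)e(x)h(u)^{-1}=e(u^2x).\tag{1}$$
So $h(u)\in\Gamma_V$, and each $e(u)$ is conjugate in $\Gamma_V$ to its fourth and ninth powers. The elements $w$ and $e(1)w$ have orders 4 and 3.

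**Lemma 2.1.** *The group $\Gamma_V$ is perfect, and is normally generated by $e(u)w$ for each $u\in U$. Evaluation identifies $V$ with an open and closed subscheme of $\mathcal X(\Gamma_V)$, consisting of Zariski dense characters.*

*Proof.* In the abelianization, $e(u)^3=e(u)^8=1$, so $e(u)=1$. Then (1) with $u=1$ gives $w=1$.

Now kill $e(u)w$. Then $e(u)^4=1$, so $e(u)=1$ and $w=1$. Since $w$ conjugates $h(v)$ to its inverse, $h(v)^2=1$. Taking $v=2,3,5$ in (1), the order of each generator $e(u')$ divides $\gcd(15,80,624)=1$.

The function $t_{e(1)}$ satisfies $x^4-4x^2+2=x$, of which $2$ is a simple root. Character schemes of finite groups are finite and reduced. Hence the equations
$$(t_{e(1)},t_w,t_{e(1)w})=(2,0,-1)$$
define an open and closed subscheme $\mathcal X_0$. These three traces are coordinates on the character scheme of a free group of rank two, and the given point is irreducible. By the principal bundle property, $\mathcal X_0$ is the scheme of representations $\rho$ with $\rho(e(1))=e(1)$ and $\rho(w)=w$.

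Take such a $\rho$ over a commutative $\mathbb C$-algebra $B$. As $\rho(e(u))$ commutes with $e(1)$, it equals $\left(\begin{smallmatrix}a&b\\0&a\end{smallmatrix}\right)$ with $a^2=1$. It has the same trace as its fourth power, so $a=1$. Write $\rho(e(u))=e(\zeta_u)$. The $\zeta_u$ satisfy the linear relations.

Since $(h(u)w)^2=w^2$, Cayley–Hamilton shows that $\rho(h(u)w)$ has trace zero. By (1), this trace is $2(1-\zeta_u\zeta_{1/u})$. So $\zeta_{1/u}=\zeta_u^{-1}$, and (1) gives $\rho(h(u))=h(\zeta_u)$. The multiplicative relations follow.

Thus $\rho$ is induced by a unique homomorphism $A\to B$, and every such homomorphism occurs. Hence $\mathcal X_0=\operatorname{Spec}(A\otimes_{\mathbb Q}\mathbb C)$, which is the disjoint union of the conjugates of $V$. The image of each of these representations contains $\mathrm{SL}_2(\mathbb Z)$, so it is Zariski dense. ∎

Write $\mu,\lambda$ for the meridian and longitude of a knot $J\subset S^3$. Call a 3-manifold *standard* if it is a knot exterior, or the homology sphere obtained by filling a knot exterior along $\mu\lambda^2$.

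**Lemma 2.2.** *Let $\Gamma$ be finitely generated and normally generated by $g$. Then some knot group surjects onto $\Gamma$ with $\mu\mapsto g$. If also $\Gamma$ is perfect and $g^3=1$, then the group of some closed standard manifold surjects onto $\Gamma$.*

*Proof.* The first statement is the theorem of González-Acuña and Johnson [J]. For perfect $\Gamma$, the theorem of Johnson and Livingston [JL] says that one can also prescribe $\lambda\mapsto g'$, provided $g'$ commutes with $g$ and their Pontryagin product in $H_2(\Gamma)$ vanishes. Take $g'=g$. The product vanishes because $H_2$ of a cyclic group is zero. Then $\mu\lambda^2\mapsto1$. ∎

## 3. Regluing along a holed disc

Let $S$ be a disc with holes in the interior of $M$. Its *standard generators* are based loops around the holes, forming a basis of $\pi_1S$. Thicken $S=S\times0$ to $H=S\times[0,1]$, and let $Y=\overline{M\setminus H}$.

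For a diffeomorphism $\beta$ of $S$ that is the identity near $\partial S$, let $M_\beta$ be obtained by cutting along $S\times1$ and regluing by $\beta$. By van Kampen's theorem,
$$\pi_1M_\beta/\langle\!\langle\pi_1S\rangle\!\rangle=\pi_1Y/\langle\!\langle\pi_1\partial H\rangle\!\rangle=\pi_1M/\langle\!\langle\pi_1S\rangle\!\rangle.\tag{2}$$

Let $M$ be standard, with knot $J$. Call $S$ *admissible* if it is obtained from an embedded disc $D\subset S^3$, transverse to $J$, by removing interior subdiscs that cover $D\cap J$. If $M$ is closed, we also require the boundary of each subdisc to have linking number zero with $J$.

**Lemma 3.1.** *Let $M$ be standard.*

(a) *If $S$ is admissible, then $M_\beta$ is standard of the same kind, with the same meridian.*

(b) *Any $r_1,\dots,r_s\in\pi_1M$ are represented by the standard generators of an admissible $S$.*

(c) *Given also $g_1,\dots,g_b\in\pi_1M$, there is an admissible $S$ with standard generators $y_{i,l}$ ($1\le i\le s$, $0\le l\le b$) such that $y_{i,0}$ represents $r_i$ and, for $l\geq1$,*
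$$y_{i,l}=g_{i,l}\,y_{i,0}\,g_{i,l}^{-1}\quad\text{in }\pi_1Y,\tag{3}$$
*where $g_{i,l}\in\pi_1Y$ maps to $g_l\in\pi_1M$.*

Since (3) holds in $Y$, it survives every regluing.

*Proof.* (a) Extend $\beta$ by the identity to $D$. The extension is isotopic to the identity rel $\partial D$. So the regluing turns $S^3$ into $S^3$, and $J$ into a knot with the same tubular neighbourhood. In the closed case, the linking number with $J$ kills $\pi_1S$. By (2), applied to the knot exterior, it defines a homomorphism on the new knot group with $\mu\mapsto1$ and $\lambda\mapsto0$. So the longitude is also unchanged.

(b) In the closed case, lift each $r_i$ to the knot group and multiply by a power of $\mu\lambda^2$ to make its linking number zero. Write each $r_i$ as a product of conjugates of $\mu^{\pm1}$. For each factor take a small meridian disc of $J$. Join these discs, in order, to a base disc by thin disjoint bands following the conjugating paths. A half twist in a band changes the sign of its factor. The union is an embedded disc $D$. For each $i$, remove a subdisc containing the points of $D\cap J$ that belong to $r_i$.

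(c) Start with $S_0\subset D$ from (b). Take a product neighbourhood $D\times[0,b+1]$ in which $J$ is vertical. For $l=1,\dots,b$, join $D\times0$ to $D\times l$ by a band, attached near the base points on the boundaries and compatible with the coorientations. Choose it so that its core, closed up by the vertical arc, represents $g_l$.

The bands can be taken disjoint from each other, from $J$, and otherwise from the product neighbourhood. Indeed, an intersection of a path with $D$ can be pushed off $D$ along an arc in $D\setminus J$. The union of the discs and bands is a disc. Let $S$ be the union of the bands and the surfaces $S_0\times l$, thickened by a small amount.

The vertical annulus over the boundary of the $i$-th hole of $S_0$ lies in $Y$. It gives a free homotopy in $Y$ from $y_{i,l}$ to $y_{i,0}$. The conjugating loop follows band $l$, crosses $S_0\times l$ to the hole, descends the annulus, and returns by the parallel path in $S_0\times0$. In $M$ this loop represents $g_l$. ∎

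## 4. Isolating the characters of a quotient

Below, *generic* means outside a proper Zariski closed subset. Generic integer vectors always exist.

**Lemma 4.1.** *Let $W$ be a finite-dimensional complex vector space with a symmetric bilinear form. Let $P\subset(W\oplus W)^q$ be a subspace isotropic for*
$$\omega\big((u,v),(u',v')\big)=\sum_j\big(\langle u_j,v_j'\rangle-\langle v_j,u_j'\rangle\big).$$
*For $n\in\mathbb C^q$, put $P_n=\{(u,v)\in P: u_j+n_jv_j=0\ \text{for all } j\}$. For generic $n$, every $(u,v)\in P_n$ satisfies $\langle v_j,v_j\rangle=0$ for all $j$.*

*Proof.* Over the Zariski open set where $\dim P_n$ is minimal, the spaces $P_n$ form a vector bundle. Extend a given vector to a local section $x(n)=(-n_iv_i(n),v_i(n))_i$. Both $x$ and $\partial x/\partial n_j$ lie in $P$, so
$$0=\omega(x,\partial x/\partial n_j)=\langle v_j,v_j\rangle.\qquad∎$$

Let $E$ be an oriented 3-manifold whose boundary consists of tori $T_1,\dots,T_q$, with positively oriented bases $\mu_j,\lambda_j$. The sum of the classes $[T_j]$ vanishes in $H_2(E)$. So for every representation $\rho$ and all $z,z'\in H^1(E;\operatorname{Ad}\rho)$,
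$$\sum_j\langle z\cup z'\rangle[T_j]=0.\tag{4}$$

Let $\widetilde R$ be the variety of representations of $\pi_1E$ together with an invariant line for each $\pi_1T_j$. Every representation admits such lines. Let $m_j,l_j$ be the eigenvalues of $\mu_j,\lambda_j$ on the $j$-th line, and let $\mathcal E\subset(\mathbb C^*)^{2q}$ be the image of $\widetilde R$ under these functions. It is a constructible set.

**Lemma 4.2.** *For generic $n\in\mathbb Z^q$, the map $\mathcal E\to(\mathbb C^*)^q$ given by $(m_jl_j^{n_j})_j$ has finite fibres.*

*Proof.* Along a holomorphic path in $\widetilde R$, the restriction to $T_j$ can be conjugated to be upper triangular. So the tangent cocycle restricts on $T_j$ to the class of an upper triangular cocycle, with diagonal entries $\pm d\log m_j$ on $\mu_j$ and $\pm d\log l_j$ on $\lambda_j$. The trace form on upper triangular matrices depends only on their diagonals. Thus (4) gives
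$$\sum_jd\log m_j\wedge d\log l_j=0\tag{5}$$
on the smooth locus of $\widetilde R$.

Let $Z\to\widetilde R$ be the disjoint union of resolutions of the irreducible components. Choose a smooth compactification $\overline Z$ whose boundary $\bigcup D_i$ has simple normal crossings. Equation (5) holds on $Z$. Let $\nu_i\in\mathbb Z^{2q}$ list the orders of the functions $m_j,l_j$ along $D_i$.

If $D_i$ meets $D_{i'}$, the double residue of (5) along their intersection gives $\omega(\nu_i,\nu_{i'})=0$. So for each point of $\overline Z$, the vectors $\nu_i$ of the divisors through it span an isotropic subspace $P\subset\mathbb C^{2q}$. Only finitely many such $P$ arise. By Lemma 4.1 with $W=\mathbb C$, for generic $n$ all of them have $P_n=0$.

Suppose that a fibre is infinite. Then $Z$ contains an irreducible curve on which all $m_jl_j^{n_j}$ are constant, but some $m_j$ or $l_j$ is not. At some point of the smooth projective model of this curve, the vector of orders of the $m_j,l_j$ is nonzero. This vector is a linear combination of the $\nu_i$ of the divisors through the image point in $\overline Z$. It is therefore a nonzero element of some $P_n$, a contradiction. ∎

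Now let $M$ be standard and let $\Gamma=\pi_1M/\langle\!\langle r_1,\dots,r_s\rangle\!\rangle$. Take $S$ from Lemma 3.1(c), with $g_1,\dots,g_b$ generating $\pi_1M$.

Choose simple closed curves $c_1,\dots,c_p$ in $S$, one around each hole and one around each pair of holes. Place them at distinct levels in $H$, and let $E$ be the exterior of this link in $M$. Let $\mu_j$ be the meridians and $\lambda_j$ the longitudes given by the level surfaces, based by paths in $H$.

For $n\in\mathbb Z^p$, let $M_n$ be the filling of $E$ along the curves $\mu_j\lambda_j^{n_j}$. Each filling amounts to a power of a Dehn twist along $c_j$. So $M_n=M_\beta$ for a product $\beta$ of such powers. By (2) there is an epimorphism $\pi_1M_n\to\Gamma$. By (3), its kernel $N$ is normally generated by the $y_{i,0}$.

Dehn twists act trivially on the homology of a planar surface. Hence $\lambda_j$ is still homologous to $c_j\subset S$ inside the surgered copy of $H$.

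**Lemma 4.3 (trace test).** *Let $\rho$ be an irreducible representation of $\Gamma$.*

(a) *Let $\xi:N\to\mathfrak g$ be a homomorphism with $\xi(gxg^{-1})=\operatorname{Ad}\rho(g)\,\xi(x)$ for all $g\in\pi_1M_n$. If $\langle\xi(\lambda_j),\xi(\lambda_j)\rangle=0$ for all $j$, then $\xi=0$.*

(b) *$X^{\rm irr}(\Gamma)$ is open in $\Omega=\{\chi\in X(M_n):\chi(\lambda_j)=2\text{ for all }j\}$.*

*Proof.* (a) Up to sign, the $\xi(\lambda_j)$ are the vectors $\xi(y_{i,l})$ and their pairwise sums. By polarization, they span a totally isotropic subspace of $\mathfrak g$. Such a subspace has dimension at most one.

Suppose some $\xi(y_{i,0})$ is nonzero. Then it is nilpotent, and by (3) its span is invariant under every $\operatorname{Ad}\rho(g_l)$. Its kernel in $\mathbb C^2$ is then a $\rho$-invariant line, which is impossible. So $\xi$ vanishes on normal generators of $N$, and hence on $N$.

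(b) Otherwise the principal bundle property and curve selection give a representation $\rho_\epsilon:\pi_1M_n\to\mathrm{SL}_2(\mathbb C[[\epsilon]])$ with three properties:

* $\rho_0$ is an irreducible representation of $\Gamma$;
* $\rho_\epsilon(N)\neq1$;
* $\operatorname{tr}\rho_\epsilon(\lambda_j)=2$ for all $j$.

Let $d\ge1$ be maximal with $\rho_\epsilon(N)\equiv1\bmod\epsilon^d$. For $x\in N$, write $\rho_\epsilon(x)=1+\epsilon^d\xi(x)+\cdots$. Then $\xi:N\to\mathfrak g$ is a nonzero equivariant homomorphism, and
$$2-\operatorname{tr}\rho_\epsilon(x)=\det(\rho_\epsilon(x)-1)=-\tfrac12\epsilon^{2d}\langle\xi(x),\xi(x)\rangle+\cdots.$$
Taking $x=\lambda_j$ contradicts (a). ∎

**Theorem 4.4 (isolation).** *Let $M$ be standard and let $\pi_1M\to\Gamma$ be an epimorphism. There are a standard manifold $M'$ of the same kind and an epimorphism $\pi_1M'\to\Gamma$, with the same image of $\mu$, such that the following holds.*

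(a) *If $M$ is closed, then $X^{\rm irr}(\Gamma)$ is open in $X(M')$. We can also arrange that $T_\chi\mathcal X(M')=T_\chi\mathcal X(\Gamma)$ at one prescribed irreducible character $\chi$.*

(b) *If $M$ is a knot exterior, then $\{\chi\in X^{\rm irr}(\Gamma):\chi(\mu)\notin C\}$ is open in $X(M')$ for some finite set $C\subset\mathbb C$.*

*Proof.* By the Hilbert basis theorem, finitely many elements $r_i$ of the kernel cut out the scheme $\mathcal R(\Gamma)$ in $\mathcal R(M)$. So we may replace $\Gamma$ by $\pi_1M/\langle\!\langle r_i\rangle\!\rangle$. We take $M'=M_n$ for generic $n$. It is standard by Lemma 3.1(a).

(a) Representations of $\pi_1M_n$ satisfy $m_jl_j^{n_j}=1$. By Lemma 4.2, each $t_{\lambda_j}$ takes finitely many values on $X(M_n)$. So $\Omega$ is open in $X(M_n)$, and Lemma 4.3(b) gives the first claim.

Let $\chi=\chi_\rho$. As $\rho$ is trivial on each $\pi_1T_j$, evaluation on $\mu_j,\lambda_j$ defines a map $H^1(E;\operatorname{Ad}\rho)\to(\mathfrak g\oplus\mathfrak g)^p$. Its image $P$ does not depend on $n$, and is isotropic by (4). A cocycle $z$ of $\pi_1M_n$ gives an element of $P_n$. For generic $n$, Lemma 4.1 yields $\langle z(\lambda_j),z(\lambda_j)\rangle=0$ for all $j$. By Lemma 4.3(a), $z|_N=0$. So $z$ comes from $\Gamma$.

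(b) Give the torus $\partial M$ the index $0$, and take $(n_0,n)$ generic in Lemma 4.2. On the part of $\mathcal E$ coming from $M_n$, the function $m_0l_0^{n_0}$ has finite fibres. So this part has dimension at most one. Hence so does the closure of the image of
$$\Psi=(t_\mu,t_{\lambda_1},\dots,t_{\lambda_p}):X(M_n)\to\mathbb C^{p+1}.$$
The components of this closure other than the line $\mathbb C\times\{(2,\dots,2)\}$ meet that line in a finite set $C\times\{(2,\dots,2)\}$. The preimage under $\Psi$ of the complement of these components is $\Omega\setminus t_\mu^{-1}(C)$, which is therefore open. Now apply Lemma 4.3(b). ∎

The isotropy (5) goes back to Neumann–Zagier and Hodgson. The use of orders of vanishing follows Bergman's logarithmic limit sets. For related results on generic fillings of one cusp, see [MM].

## 5. Hyperbolicity, and Theorems A, D(1) and D(2)

**Lemma 5.1.** *If $\pi^*\to\pi$ is an epimorphism of finitely generated groups with perfect kernel, then $\mathcal X(\pi)$ is an open and closed subscheme of $\mathcal X(\pi^*)$.*

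*Proof.* Let $B$ be a local Artin $\mathbb C$-algebra. The kernel of $\mathrm{SL}_2(B)\to\mathrm{SL}_2(\mathbb C)$ is nilpotent, so it has no nontrivial perfect subgroup. Hence a representation of $\pi^*$ over $B$ factors through $\pi$ whenever its reduction does. So the closed immersion $\mathcal R(\pi)\to\mathcal R(\pi^*)$ induces isomorphisms of completed local rings, and is open. The corresponding idempotent is conjugation invariant, so it descends to $\mathcal X(\pi^*)$. ∎

**Lemma 5.2.** *If $M$ is a homology sphere, or the exterior of a knot in $S^3$, there is a hyperbolic $M^*$ of the same kind and an epimorphism $\pi_1M^*\to\pi_1M$ with perfect kernel.*

*Proof.* For knots this is due to Kawauchi. Every knot in $S^3$ has an imitation that is a hyperbolic knot in $S^3$ [K2], and imitation maps induce epimorphisms with perfect kernel on the groups of the exteriors [K1].

For closed $M$ we use Myers' theorem [My]: in an orientable 3-manifold, a proper 1-manifold meeting each boundary sphere at least twice is homotopic rel boundary to one with *excellent* exterior. Excellent means Haken, boundary-irreducible, atoroidal and anannular.

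Apply this to two boundary-parallel arcs in the complement of a ball in $M$. The ball and the new arcs thicken to a genus two handlebody $H$, with excellent exterior and with $\pi_1H\to\pi_1M$ trivial. Apply the theorem again to find a null-homotopic knot $c\subset H$ with excellent exterior in $H$.

The exterior of $c$ in $M$ is a union of two excellent manifolds along a genus two boundary component, so it is excellent. By Thurston's hyperbolization and Dehn surgery theorems, $1/n$-surgery on $c$ gives a hyperbolic manifold $M^*$ for large $n$. Here the framing comes from a Seifert surface in $H$.

Let $H^*$ be the surgered handlebody. The map $H_1(\partial H)\to H_1(H^*)$ is onto, with the same kernel as for $H$. Killing $\pi_1H^*$ gives an epimorphism $\pi_1M^*\to\pi_1M$. The cover corresponding to its kernel is obtained from the universal cover of $M$ by replacing each lift of $H$ by $H^*$. By Mayer–Vietoris, this cover has $H_1=0$. So the kernel is perfect, and $H_1(M^*)=H_1(M)=0$. ∎

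By these two lemmas, it suffices to prove all our existence statements without the word "hyperbolic".

**Proof of Theorem A.** By Lemmas 2.1 and 2.2 with $g=e(1)w$, the group $\Gamma_V$ is a quotient of the group of a closed standard manifold. Apply Theorem 4.4(a). The variety $V$ is closed in $X(\Gamma_V)$ and open in $X^{\rm irr}(\Gamma_V)$. So it is closed and open in $X(M')$. ∎

**Proof of Theorem D(1) and (2).** For (1), choose $u\in U$ nonconstant on $V$. Apply Lemma 2.2 with $g=e(u)w$, whose trace is $-u$, and then Theorem 4.4(b). The variety $V$ is closed in $X(M')$, and a nonempty open subset of $V$ is open in $X(M')$. So $V$ is an irreducible component. For (2), apply the same construction to $V\times\mathbb C^*$, with $u$ the last coordinate. ∎

## 6. Local rings: proof of Theorem C

### 6.1. The potential

Let $M=H_1\cup_\Sigma H_2$ be a Heegaard splitting of a closed oriented manifold. Let $\chi$ be the character of an irreducible representation $\rho$ defined over a field $k\subset\mathbb C$. We work over $k$, in the formal neighbourhood of $\chi$ in $\mathcal X(\Sigma)$. Let $(\mathcal O,\mathfrak m)$ be its local ring.

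This neighbourhood is smooth and symplectic [G1]. The subschemes $L_i=\mathcal X(H_i)$ are smooth and Lagrangian [S]. By [HP, Theorem 1], ideals of character schemes are generated relator by relator. Hence $\mathcal X(M)=L_1\cap L_2$ as schemes.

Choose formal Darboux coordinates $(q,p)$ with $L_1=\{p=0\}$ and with $L_2$ transverse to $\{q=0\}$. Then $L_2=\{p=dF(q)\}$ for a series $F$ of order at least two.

After a linear change, write $q=(x,x')$, where the kernel of the Hessian of $F$ is $\{x'=0\}$. This kernel is $T=T_\chi\mathcal X(M)$, and $x$ may restrict to any given linear coordinates on $T$. Solve $\partial F/\partial x'=0$ for $x'=x'(x)$, a series of order at least two. The *potential*
$$f_M(x)=F(x,x'(x))$$
has order at least three, and
$$\widehat{\mathcal O}_{\mathcal X(M),\chi}=k[[x]]/(\partial f_M).\tag{6}$$

Nakayama's lemma gives the following finite determinacy statement:
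$$(x)^b\subset(\partial f)\ \text{ and }\ f'\equiv f\bmod (x)^{b+2}\quad\Longrightarrow\quad(\partial f')=(\partial f).\tag{7}$$

**Proof of (1)⇒(3).** An isolated point of $\mathcal X(M)$ is algebraic, so $k$ can be taken to be a number field. Use (6), and truncate $f_M$ by (7). ∎

**Proof of the last assertion of Theorem C.** Suppose the ring occurs, and put $I=(x,y)$. Comparing embedding dimensions in (6) and changing coordinates, we get $f\in\mathbb C[[x,y,z_1,\dots,z_l]]$ with $f(0)=0$ and $(\partial f)=I^2$.

The series $f(0,0,z)$ has zero derivative, so it vanishes. Since $f_x,f_y\in I^2$, it follows that $f\in I^3$. Hence every $f_{z_i}$ lies in $I^3$. By Nakayama's lemma, $f_x$ and $f_y$ generate $I^2$. But $I^2$ needs three generators. ∎

The implication (2)⇒(1) is trivial. It remains to prove (3)⇒(2).

### 6.2. Changing the potential

For $\Phi\in\mathfrak m^3$, let $\psi_\Phi^s$ be its Hamiltonian flow at time $s$. It is tangent to the identity. So $\psi_\Phi^s(L_2)$ is again a graph with the same Hessian, and it has a potential in the same coordinates.

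**Lemma 6.1.** *Let $\Phi\in\mathfrak m^d$ with $d\ge3$, and let $\Phi_d$ be its term of degree $d$. Replacing $L_2$ by $\psi^s_\Phi(L_2)$ changes the potential by $\pm s\,\Phi_d|_T$ modulo $(x)^{d+1}$.*

*Proof.* The generating functions satisfy the Hamilton–Jacobi equation $\partial_sF_s=\pm\Phi(q,dF_s)$. Since $\partial F_s/\partial x'$ vanishes at $q=(x,x_s'(x))$, the $s$-derivative of the potential is $\pm\Phi(q,dF_s)$ evaluated there. At that point, $(q,dF_s)=(x,0,0)+O(x^2)$. ∎

The next lemma produces such flows from commutators of Dehn twists. It is modelled on the realization of Milnor invariants by commutators of pure braids.

**Lemma 6.2.** *Let $S\subset\Sigma$ be a disc with $d\ge3$ holes, with standard generators $y_1,\dots,y_d$, and suppose that $\rho(\pi_1S)=1$. Let $\xi_a:T_\chi\mathcal X(\Sigma)\to\mathfrak g$ be evaluation of cocycles on $y_a$. Then some diffeomorphism supported in $S$ acts as $\psi_\Phi^1$, where $\Phi\in\mathfrak m^d$ and*
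$$\Phi_d=\pm\big\langle[\cdots[[\xi_1,\xi_2],\xi_3],\dots,\xi_{d-1}],\ \xi_d\big\rangle.$$

*Proof.* Choose a formal section $\tilde\rho$ of $\mathcal R(\Sigma)\to\mathcal X(\Sigma)$ through $\rho$. Put $Z_a=\log\tilde\rho(y_a)\in\mathfrak g\otimes\mathfrak m$. Its linear term is $\xi_a$. A conjugation-invariant power series of order $j$ in $Z_1,\dots,Z_d$ defines an element of $\mathfrak m^j$.

For $a<d$, let $\gamma_a=y_ay_{a+1}$ be the simple closed curve around holes $a$ and $a+1$. Put
$$W_a=\log(e^{Z_a}e^{Z_{a+1}}),\qquad \eta_a=\tfrac12\langle W_a,W_a\rangle.$$
By Goldman's theorem [G2], with a suitable sign convention, the Hamiltonian flow of $\eta_a$ inserts $\exp(\pm sW_a)$ into the holonomy of a loop at each crossing with $\gamma_a$. So its time-one map is a Dehn twist $\tau_a$ along $\gamma_a$.

On $\pi_1S$, this flow conjugates $y_a$ and $y_{a+1}$ by $\exp(sW_a)$ and fixes the other generators. Hence, on invariant series, $\{\eta_a,\cdot\}$ is the derivation that kills the other variables and sends
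$$Z_a\mapsto[W_a,Z_a]=[Z_{a+1},Z_a]+\cdots,\qquad Z_{a+1}\mapsto[W_a,Z_{a+1}]=[Z_a,Z_{a+1}]+\cdots.$$
It preserves invariant series and raises their order. Since Lie monomials are combinations of nested brackets, every Poisson monomial of length $j$ in the $\eta_a$ lies in $\mathfrak m^{j+1}$.

The leading term of $\{\eta_2,\eta_1\}$ is
$$\langle Z_1+Z_2,[Z_3,Z_2]\rangle=-\langle[Z_1,Z_2],Z_3\rangle.$$
If $Q$ is a Lie polynomial in $Z_1,\dots,Z_{a-1}$, then $\{\eta_a,\langle Q,Z_a\rangle\}$ has leading term $-\langle[Q,Z_a],Z_{a+1}\rangle$. By induction,
$$\Phi'=\{\eta_{d-1},\{\cdots\{\eta_2,\eta_1\}\cdots\}\}$$
has the required term of degree $d$.

On each $\mathcal O/\mathfrak m^j$, the operators $\{\eta_a,\cdot\}$ generate a nilpotent Lie algebra, so the Baker–Campbell–Hausdorff formula applies. It shows that the commutator $[\tau_{d-1},[\cdots[\tau_2,\tau_1]\cdots]]$ acts as $\psi_\Phi^1$, where $\Phi$ is $\pm\Phi'$ plus a rational series of Poisson monomials of length at least $d$. Those monomials lie in $\mathfrak m^{d+1}$. ∎

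### 6.3. Proof of (3)⇒(2)

Let $\Lambda$ be the Milnor algebra of $f\in k[x_1,\dots,x_n]$, with $k$ a number field. By eliminating the nondegenerate variables as in §6.1 and using (7), we may assume that $f\in(x)^3$. By (7), there is $D$ such that $(\partial f)$ is determined by $f$ modulo $(x)^{D+1}$.

*Step 1: zero potential.* Let $\Theta$ be a $\mathbb Q$-basis of $k$. Take $V=(\mathbb C^*)^n$ over $k$, with coordinates $z_i$. Choose $U$ to contain all $z_i$, $\theta$ and $\theta z_i$, for $\theta\in\Theta$. Let $\rho$ be evaluation at $z=(1,\dots,1)$, and let $\chi$ be its character.

Lemma 2.2 and Theorem 4.4(a) give a closed standard $M$ with $\pi_1M\twoheadrightarrow\Gamma_V$ and $T=T_\chi\mathcal X(M)=T_\chi V$. Since $\mathcal X(M)$ contains $V$, it is smooth of dimension $n$ at $\chi$. So by (6) its potential is zero, for any Heegaard splitting. Use the coordinates $x_i=dz_i$ on $T$.

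*Step 2: one diffeomorphism for each monomial.* Let $\mathsf e,\mathsf h,\mathsf f$ be the usual basis of $\mathfrak g$. The elements
$$e(\theta z_i)e(\theta)^{-1},\qquad h(z_i),\qquad we(z_i)^{-1}e(1)w^{-1}$$
of $\Gamma_V$ lie in $\ker\rho$. Evaluating cocycles on them gives the linear maps $\theta x_i\mathsf e$, $x_i\mathsf h$ and $x_i\mathsf f$ on $T$.

Let $\alpha=\theta x_{i_1}\cdots x_{i_d}$ range over all products of an element of $\Theta$ and a monomial of degree $d$, with $3\le d\le D$. For each $\alpha$, list $d$ elements of $\pi_1M$, killed by $\rho$, whose evaluation maps are
$$\theta x_{i_1}\mathsf e,\quad x_{i_2}\mathsf h,\ \dots,\ x_{i_{d-1}}\mathsf h,\quad x_{i_d}\mathsf f.$$
By Lemma 3.1(b), one admissible surface $S$ realizes all these lists, each as a block of consecutive holes.

Choose a Heegaard surface containing $S$. To obtain one, add 1-handles to $S\times[0,1]$ until the complement is a handlebody, and slide their feet off $S$. For $\beta$ supported in $S$, with a suitable convention for the action, $\mathcal X(M_\beta)=L_1\cap\beta(L_2)$ near $\chi$.

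Apply Lemma 6.2 to a subsurface surrounding each block. We obtain diffeomorphisms $\beta_\alpha$ supported in $S$, with Hamiltonians $\Phi_\alpha\in\mathfrak m^{d}$ whose terms of degree $d$ restrict on $T$ to $\pm2^{d-2}\alpha$.

*Step 3: solving for the exponents.* Apply the flows $\psi_{\Phi_\alpha}^{s_\alpha}$ to $L_2$ in order of increasing degree, and let $f_s$ be the resulting potential. Its coefficients lie in $k[s]$. Indeed, the flows have polynomial coefficients, and the implicit function theorem is used only with linear parts independent of $s$.

By Lemma 6.1, the part of $f_s$ of degree $d$ is
$$\sum_{\deg\alpha=d}\big(\pm2^{d-2}s_\alpha+R_\alpha(s)\big)\,\alpha.$$
Here $R_\alpha$ is a polynomial in the variables $s_{\alpha'}$ with $\deg\alpha'<d$. It has rational coefficients, because the $\alpha$ of degree $d$ form a $\mathbb Q$-basis of the forms of degree $d$ over $k$. It has no constant term, by Step 1.

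We can therefore solve
$$f_s\equiv \kappa f\mod (x)^{D+1}$$
recursively. Each $s_\alpha$ is a polynomial in $\kappa$ with rational coefficients and no constant term. For a sufficiently divisible integer $\kappa>0$, all the $s_\alpha$ are integers.

Let $\beta$ be the corresponding product of the $\beta_\alpha^{s_\alpha}$. By Lemma 3.1(a), $M_\beta$ is a closed standard manifold. By (6) and (7), its local ring at $\chi$ is $\mathbb C[[x]]/(\partial(\kappa f))=\Lambda$. Lemmas 5.1 and 5.2 complete the proof. ∎

## 7. Non-reduced knots: Theorem D(3) and (4)

We attach a cable space, as in [SZ] and [HP, §8]. Let $K$ be the cable of $J$ with slope $\sigma=\mu^p\lambda^q$, where $q\ge2$. Its group is
$$\pi_K=\langle\pi_J,c\mid c^q=\sigma\rangle.$$
Let $\mathcal R^-\subset\mathcal R(J)$ be the subscheme defined by $\rho(\sigma)=-1$. Let $Q\subset\mathrm{SL}_2$ be the smooth surface $\operatorname{tr}c=2\cos(\pi/q)$. On $Q$ we have $c^q=-1$, so $\mathcal R^-\times Q\subset\mathcal R(K)$.

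**Lemma 7.1.** *The schemes $\mathcal R^-\times Q$ and $\mathcal R(K)$ agree near any point $(\rho,c)\in\mathcal R^-\times Q$ at which $c$ does not commute with $\rho(\mu)$.*

*Proof.* By Cayley–Hamilton, $c^q=P_q(\operatorname{tr}c)\,c-P_{q-1}(\operatorname{tr}c)$, where $P_q(2\cos\theta)=\sin q\theta/\sin\theta$. Since $\sigma$ commutes with $\mu$, the universal representation of $\pi_K$ satisfies
$$P_q(\operatorname{tr}c)\,(c\mu-\mu c)=0.$$
Near the given point, some entry of $c\mu-\mu c$ is a unit. So $P_q(\operatorname{tr}c)=0$. The roots of $P_q$ are simple, so $\operatorname{tr}c=2\cos(\pi/q)$ in the local ring. Hence $\sigma=c^q=-1$ there. ∎

**Proof of D(3).** By §6.3, $\Lambda$ is the local ring at an irreducible character of a closed standard manifold $M$. Let $J$ be its knot, and take $\sigma=\mu\lambda^2$. Twisting by the sign character $\mu\mapsto-1$ identifies $\mathcal R(M)$ with $\mathcal R^-$.

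An irreducible representation has noncentral meridian, so Lemma 7.1 applies for a suitable $c$. Pass to quotients by the free $\mathrm{PGL}_2$-actions. Near the character of $(\rho,c)$, the scheme $\mathcal X(K)$ is then smooth of relative dimension two over $\mathcal X(M)$. So its completed local ring is $\Lambda[[s_1,s_2]]$. Now apply Lemmas 5.1 and 5.2. ∎

**Proof of D(4).** Let $J$ be the trefoil with $\pi_J=\langle a,b\mid aba=bab\rangle$, $\mu=a$ and $\lambda=(ab)^3a^{-6}$. Take $\sigma=\mu^6\lambda^5$. Put $x=t_a$ and $z=t_{ab}$.

The scheme $\mathcal X(J)$ is the plane curve $(z-1)(x^2-z-2)=0$ [HP, §5]. The second factor describes the reducible characters. The point $\chi_0=(\sqrt3,1)$ is a node, and the diagonal representation with this character sends $\sigma$ to $-1$.

Near $\chi_0$ we have $x^2\ne4$. Since $\sigma$ commutes with $a$, the universal representation satisfies $\sigma=u+va$ there, with scalar functions $u,v$. They are linear combinations of $t_\sigma$ and $t_{a\sigma}$ over $\mathbb C[x,(x^2-4)^{-1}]$, so they are invariant. We have $u(\chi_0)=-1$, $v(\chi_0)=0$, and $u^2+uvx+v^2=1$.

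Hence, over a neighbourhood of $\chi_0$, the single equation $v=0$ defines $\mathcal R^-$. Taking invariants is exact, so the local ring of $\mathcal R^-/\!/\mathrm{SL}_2$ at $\chi_0$ is $\mathcal O_{\mathcal X(J),\chi_0}/(v)$. As $\chi_0$ is a node, this ring has embedding dimension at least one.

On the other hand, it has Krull dimension zero. An irreducible representation has $(ab)^3=-1$, so $\sigma=-1$ forces $a^{24}=1$. For a reducible representation, $\sigma=-1$ forces the eigenvalues of $a$ to be sixth roots of $-1$. In both cases $x$ takes finitely many values.

So this local ring is not reduced. Therefore $\mathcal R^-$ is non-reduced at some $\rho$ above $\chi_0$. Choose $c\in Q$ with no eigenvector in common with $\rho(a)$. By Lemma 7.1, $\mathcal R(K)$ is non-reduced at the irreducible representation $(\rho,c)$. By the principal bundle property, $\mathcal X(K)$ is non-reduced at its character. ∎

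The nilpotent here has the same origin as those at the exceptional abelian characters in [D].

## 8. Unitary representations: proof of Theorem B

We encode arithmetic by relators, in the tradition of von Staudt, Mnëv and [KM2].

Identify $\mathrm{SU}(2)$ with the unit quaternions. Let $I$ be a binary icosahedral subgroup containing $\mathbf i,\mathbf j,\mathbf k$ and $\frac12(1+\mathbf i+\mathbf j+\mathbf k)$. It is perfect, and each noncentral element normally generates it.

Let $\Gamma_m$ be the amalgam of copies $I_0,\dots,I_m$ of $I$ over $\langle\mathbf i\rangle$. It is perfect, and is normally generated by an element of order three in $I_0$. So Lemma 2.2 applies to all its quotients.

Consider the $\mathrm{SU}(2)$-representations of $\Gamma_m$ whose restriction to each factor is conjugate to the inclusion. They are irreducible and form an open set. Normalize them to be the inclusion on $I_0$. On $I_a$ they are then given by conjugation by $e^{\mathbf i\alpha_a/2}$, for a unique $\alpha_a\in\mathbb R/2\pi\mathbb Z$. So their conjugacy classes form an $m$-torus.

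The word $\mathbf j_a\mathbf j_0^{-1}$ maps to $e^{\mathbf i\alpha_a}$. Conjugating it by elements of $I_0$ gives words mapping to $e^{\mathbf j\alpha_a}$ and $e^{\mathbf k\alpha_a}$. On the open set where all $|\alpha_a|<\pi/2$, use the real coordinates $\tan\alpha_a$.

Let $x=\tan\alpha$, $y=\tan\alpha'$ and $z=\tan\alpha''$ be among these coordinates. Each of the following conditions can be imposed by a relator.

* **Constants** $x=\tan\pi r$, with $r$ rational. Use a suitable power of $e^{\mathbf i\alpha}$, and restrict $x$ to a small open interval.
* **The operation** $z=x\oplus y:=(x+y)/(1-xy)$. Use $(e^{\mathbf i\alpha}e^{\mathbf i\alpha'}e^{-\mathbf i\alpha''})^2=1$.
* **Multiplication** $z=xy$. Use $(e^{\mathbf i\alpha}e^{\mathbf j\alpha'}e^{-\mathbf k\alpha''}\mathbf k)^2=\mathbf i^2$. A unit quaternion has square $-1$ exactly when its real part vanishes, and the $\mathbf k$-component of $(1+x\mathbf i)(1+y\mathbf j)(1-z\mathbf k)$ is $xy-z$.

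These give addition as well. We have $-2=(\sqrt3\cdot\sqrt3)\oplus1$, and for $s\ne1$,
$$2s+1=\sqrt3\,\Big(\big(\sqrt3\,(s\oplus1)\big)\oplus\big(-1/\sqrt3\big)\Big).$$
For positive $x,y,z$, define $s<0$ by $(-2z)s=x$. Then $z=x+y$ if and only if $y=z(2s+1)$. All auxiliary variables in this description are uniquely determined and depend continuously on $x,y,z$.

Now let $Z$ be a compact real algebraic set. By [PR], we may replace it by a homeomorphic one defined over a real number field $\mathbb Q(\vartheta)$, with $\vartheta>0$. Translate it by an integer vector into the positive orthant. Treat $\vartheta$ as a further variable, subject to its minimal polynomial and restricted to a small interval.

All the equations can now be written as $P=P'$, where $P$ and $P'$ are nonzero polynomials with nonnegative integer coefficients. Break them into additions and multiplications of positive variables, and impose these by relators as above. We obtain a quotient $\Gamma$ of some $\Gamma_m$ whose space of irreducible $\mathrm{SU}(2)$-characters has an open subset homeomorphic to $Z$.

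Lemma 2.2, Theorem 4.4(a) and §5 give a hyperbolic homology sphere $M$ with $X^{\rm irr}(\Gamma)$ open in $X(M)$. The $\mathrm{SU}(2)$-character space of $M$ embeds in $X(M)$, so $Z$ is open in it. Since $Z$ is compact, it is also closed. ∎
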